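\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cH{{\mathcal H}}
\def\cT{{\mathcal T}}
\def\cS{{\mathcal S}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\nn{{\mathsf n}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ad{\operatorname{ad}}

\begin{document}

\title{From the trapped Gross--Pitaevskii equation to its resonant limit: growth of Sobolev norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cubic defocusing Schr\"odinger equation with an isotropic harmonic trap in the plane. For every $s>1$, we construct smooth solutions that start arbitrarily small in the Sobolev space of order $s$ attached to the trap and become arbitrarily large in it, within a time polynomial in the prescribed sizes. No forcing or additional potential is used. Averaging over the linear oscillations leads to the continuous resonant equation, in which we follow a Gaussian that hands kinetic energy to a distant shell of very small mass. For a cigar-shaped trap in three dimensions, this construction and a theorem of Hani and Thomann yield global solutions with unbounded Sobolev norms.
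\end{abstract}

\section{Introduction}

A planar Bose--Einstein condensate held in an isotropic harmonic trap is described by the Gross--Pitaevskii equation
\begin{equation}\label{gp}
i\partial_t u=Hu+|u|^2u,\qquad H=-\Delta+|x|^2,\qquad x\in\R^2 .
\end{equation}
The linear flow is periodic in time and preserves all the norms $\|u\|_{\cH^s}=\|H^{s/2}u\|_{L^2}$. The energy controls the case $s=1$ for the nonlinear flow. Growth of $\|u(t)\|_{\cH^s}$ for $s>1$ signals a transfer of energy to high modes, the phenomenon of weak turbulence whose rigorous study was put forward by Bourgain \cite{bou}.

For the cubic equation on the two-dimensional torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{ckstt} constructed solutions that are initially as small, and later as large, as one wishes. Guardia and Kaloshin \cite{gk} estimated the time needed. Unbounded solutions were obtained on $\R\times\mathbb T^2$ in \cite{hptv}. These works rely on the combinatorics of plane waves, which has no counterpart for Hermite functions. For (\ref{gp}), Planchon, Tzvetkov and Visciglia \cite{ptv} proved the upper bound $O(t^{\frac23(s-1)+})$ when $s$ is an even integer. The examples of growth known to us concern modified equations: linear oscillators with a time-dependent potential \cite{fr}, the cubic oscillator with such a potential added \cite{cha}, and a coupled system in the lowest Landau level \cite{st}. To our knowledge, it has remained open whether (\ref{gp}) itself, or its resonant limit \cite{fgh,ght}, has an analogue of the theorem of \cite{ckstt}.

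In this paper we show that it does. Our main result reads as follows (theorem \ref{thgp}, section \ref{results}). Given $s>1$, $0<\delta\le1$ and $M\ge2$, there is a Schwartz solution of (\ref{gp}) such that
$$
\|u(0)\|_{\cH^s}\le\delta,\qquad \|u(T)\|_{\cH^s}\ge M,\qquad 0<T\le (M/\delta)^{C(s)} .
$$
As an application, we consider the three-dimensional equation with a trap acting in two directions. We obtain solutions whose Sobolev norms exceed a positive power of $\log t$ along a sequence of times tending to infinity (theorem \ref{thcigar}). The rate obtained in \cite{hptv} on $\R\times\mathbb T^2$ was $\exp(c\sqrt{\log\log t})$.

The approach comes from the study of Newton's cradle by Bid\'egaray-Fesquet, Dumas and James \cite{bdj}. When all linear motions share one period, averaging with a corrector reduces the small solutions to a homogeneous amplitude equation. Its invariances and localized states can then be carried back to the original system. We apply this scheme to (\ref{gp}), where the amplitude equation is the continuous resonant equation of Faou, Germain and Hani \cite{fgh}. The Gronwall estimates of \cite{bdj} cover slow times that are logarithmic in the amplitude. To reach polynomial times we prove estimates that tolerate the residual of the averaging.

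Our amplitude consists of a Gaussian and a faint shell, located at a large distance of order $N$ and carrying frequencies of order one. The Gaussian shifts the frequency of the $n$th radial mode by about $n^{-1/2}$. These shifts dephase the shell, which reaches frequencies of order $N$ after a slow time of order $N^3$. This alone produces no growth, since $\cH^s$ weighs position and frequency equally. A dilation symmetry of (\ref{gp}) then allows us to give frequency a much larger weight than position.

Several other ingredients have precedents. The dilation symmetry is classical \cite{pr,car} and is used to produce growth in \cite{fr,cha}. High modes driven by the effective potential of low modes appear in the work of Maspero and Murgante \cite{mm} on a quasilinear equation. We also use modulation \cite{wei} and a quadratic normal form \cite{sha}. The passage to a partially confined equation follows the scheme of \cite{hptv} and rests on \cite{ht}.

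The paper is organized as follows. Section \ref{dyn} derives the amplitude equation, states a theorem on its approximate solutions, and deduces our two results from it. That theorem is proved in section \ref{proof}. Section \ref{conclusion} lists what remains open, and the appendix computes the coefficients of the amplitude equation.

\section{Dynamical equations and averaging}\label{dyn}

\subsection{The model and its dilation symmetry}

We write $\|\cdot\|$ for the $L^2$ norm and $\cS$ for the Schwartz space. The Fourier transform is unitary. We use the following standard facts (see \cite{car,ght}). For $s\ge0$ one has $\|f\|_{\cH^s}\simeq\|f\|_{H^s}+\||x|^sf\|$, and $\cH^2$ is an algebra. Data in $\cS$ generate unique global solutions $u\in C^1(\R;\cS)$ of (\ref{gp}). Finally $e^{-i\pi H}=\mathrm{Id}$.

For $\lambda>0$, let $S_\lambda f(x)=\lambda f(\lambda x)$.

\begin{Lemma}\label{dil}
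If $u$ solves (\ref{gp}), the solution with initial value $S_\lambda u(0)$ equals $S_\lambda u(t)$ at all times $t\in\pi\Z$.
\end{Lemma}

\begin{proof}
Let $\rho=(\lambda^{-2}\cos^22t+\lambda^2\sin^22t)^{1/2}$ and $\theta=\int_0^t\rho^{-2}$. Since $\rho''+4\rho=4\rho^{-3}$, substitution shows that
$$
\rho^{-1}\,u(\theta,x/\rho)\,e^{i\rho'|x|^2/(4\rho)}
$$
solves (\ref{gp}). For $t\in\pi\Z$ one has $\theta=t$, $\rho=1/\lambda$ and $\rho'=0$.
\end{proof}

\subsection{The amplitude equation}

Define
$$
\cT(f_1,f_2,f_3)=2\int_0^\pi e^{itH}\Big[(e^{-itH}f_1)\,\overline{(e^{-itH}f_2)}\,(e^{-itH}f_3)\Big]dt,
$$
and $\cT(f)=\cT(f,f,f)$. The amplitude equation is
\begin{equation}\label{cr}
i\partial_\tau g=\cT(g).
\end{equation}
We recall three properties from \cite{fgh,ght}. First,
\begin{equation}\label{l2}
\|\cT(f_1,f_2,f_3)\|\le C\|f_1\|\|f_2\|\|f_3\| .
\end{equation}
Second, $\cT(Uf_1,Uf_2,Uf_3)=U\cT(f_1,f_2,f_3)$ for every $U$ in the finite-dimensional group $\mathsf G$ generated by the operators $e^{i\theta}$, $e^{i\theta H}$, $e^{i\theta|x|^2}$ and $S_\lambda$. Third, (\ref{cr}) is globally well posed in $\cH^s$ for all $s\ge0$. In particular, each solution $g$ gives rise to the solutions $\eps S_\lambda g(\eps^2\tau)$. Compact subsets of $\mathsf G$ act boundedly on every $\cH^s$.

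Let $u$ be a Schwartz solution of (\ref{gp}) and $v=\eps^{-1}e^{itH}u$. Then
$$
i\partial_tv=\eps^2\mathcal N(t,v),\qquad \mathcal N(t,v)=e^{itH}\big(|e^{-itH}v|^2e^{-itH}v\big).
$$
The map $\mathcal N$ is $\pi$-periodic in $t$, with mean $\cT/2\pi$. As in \cite{bdj}, we remove its oscillating part with a periodic corrector:
\begin{equation}\label{corr}
g(\tau)=v+i\eps^2\cY(t,v),\quad \tau=\frac{\eps^2t}{2\pi},\quad
\cY(t,v)=\int_0^t\Big(\mathcal N(t',v)-\frac{\cT(v)}{2\pi}\Big)dt'.
\end{equation}

\begin{Lemma}\label{avg}
One has $u(t)=\eps g(\tau)$ for $t\in\pi\Z$. Whenever $\|v\|_{\cH^2}\le N$ and $\eps N\le1$,
$$
\|g-v\|_{\cH^2}\le C\eps^2N^3,\qquad \|i\partial_\tau g-\cT(g)\|_{\cH^2}\le C\eps^2N^5 .
$$
\end{Lemma}

\begin{proof}
The corrector vanishes for $t\in\pi\Z$. Differentiating (\ref{corr}) gives
$$
i\partial_\tau g-\cT(g)=\cT(v)-\cT(g)-2\pi D_v\cY(t,v)[\partial_tv].
$$
The bounds follow because $\mathcal N$, $\cT$ and $\cY$ are bounded cubic maps on $\cH^2$, uniformly in $t$.
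\end{proof}

\subsection{Radial amplitudes}

Let $\mathsf L_n$ be the Laguerre polynomials. The functions
$$
h_n=(-1)^n\pi^{-1/2}\mathsf L_n(|x|^2)e^{-|x|^2/2},\qquad n\ge0,
$$
form an orthonormal basis of the radial functions. We identify $f=\sum f_nh_n$ with the sequence $(f_n)$, and set
$$
(\nn f)_n=nf_n,\qquad (K_+f)_n=nf_{n-1},\qquad (K_-f)_n=(n+1)f_{n+1},
$$
$$
L=K_--\nn,\qquad L^*=K_+-\nn .
$$
The recurrence relation of the Laguerre polynomials gives
\begin{equation}\label{ops}
H=4\nn+2,\qquad -\Delta=2\nn+1-K_+-K_-=1-L-L^*=[L,L^*].
\end{equation}
Since $(Lf)_n=f_n-(L^*f)_{n+1}$ and $(L^*f)_0=0$, we have $\|L^*f\|\le\|Lf\|+\|f\|$.

On radial functions, $\mathsf G$ is generated by the self-adjoint combinations of $1,\nn,K_+,K_-$. Differentiating the invariance of $\cT$, which is antilinear in its second argument, we obtain for every complex combination $X$ of these four operators
\begin{equation}\label{der}
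X\cT(f_1,f_2,f_3)=\cT(Xf_1,f_2,f_3)-\cT(f_1,X^*f_2,f_3)+\cT(f_1,f_2,Xf_3).
\end{equation}

Put $\beta_n=4^{-n}\binom{2n}{n}$. Then $\beta_n\simeq(1+n)^{-1/2}$ and
\begin{equation}\label{beta}
\beta_n-\beta_{n+1}=\frac{\beta_n}{2n+2}.
\end{equation}
It is shown in the appendix that $\cT(f,f',f'')_j=\sum_{j+m=k+l}C_{jm}^{kl}f_k\overline{f'_m}f''_l$ with
\begin{equation}\label{coef}
C_{jm}^{kl}=\sum\beta_{i_{11}}\beta_{i_{12}}\beta_{i_{21}}\beta_{i_{22}} .
\end{equation}
The sum runs over the $2\times2$ matrices of nonnegative integers with row sums $j,m$ and column sums $k,l$. In particular,
\begin{equation}\label{coef0}
C_{0m}^{kl}=\beta_k\beta_l,\qquad 0\le C_{1m}^{kl}\le2\beta_k\beta_l ,
\end{equation}
and $e^{-i\tau}h_0$ solves (\ref{cr}).

Fix a real nonzero $\psi\in C_c^\infty(-1,1)$. For a large integer $N$, set
$$
P=N^2,\qquad \ell=\log N,\qquad \mu=\frac1{N\ell^2},\qquad T_N=\frac{\pi(P+1)}{\beta_P}\simeq N^3 .
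$$
Our initial amplitude is
$$
g_N=h_0+w^0,\qquad w^0_n=\mu_N\,\psi\Big(\frac{n-P}{N}\Big),
$$
where $\mu_N\simeq\mu N^{-1/2}$ is chosen so that $\|w^0\|=\mu$.

\begin{Lemma}\label{data}
One has $\|(\nn-P)w^0\|\le N\mu$ and $\|Lw^0\|\le CN\mu$. For $s\ge1$,
$$
\|g_N\|_{H^s}\le C_s,\qquad \||x|^sg_N\|\le C_sN^{s-1}.
$$
\end{Lemma}

\begin{proof}
The first two bounds follow from the form of $w^0$. The last one follows from $\|w^0\|_{\cH^s}\le C_s\mu N^s$. By (\ref{ops}),
$$
(\Delta f)_n=n(f_{n+1}-2f_n+f_{n-1})+(f_{n+1}-f_n).
$$
On the support of $w^0$ one has $n\simeq N^2$, and a second difference gains $N^{-2}$. Thus $\Delta^rw^0$ has the same form as $w^0$, with a profile bounded in $C_c^\infty(\R)$ uniformly in $N$. Hence $\|\Delta^rw^0\|\le C_r\mu$ for every integer $r\ge0$.
\end{proof}

\subsection{Main results}\label{results}

The core of the paper is the following statement on approximate solutions of (\ref{cr}). It is proved in section \ref{proof}.

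\begin{Theorem}\label{thcr}
There exist $N_0$ and $c_0>0$ with the following property. Let $N\ge N_0$ and $0<T'\le T_N$. Let $g\in C^1([0,T'];\cS)$ be radial, with
$$
g(0)=g_N,\qquad \|i\partial_\tau g-\cT(g)\|_{\cH^2}\le N^{-6}\quad\text{on }[0,T'].
$$
Then $\|g(\tau)\|_{\cH^2}\le N/4$ on $[0,T']$. If $T'=T_N$, then
\begin{equation}\label{high}
\|\mathbf 1_{|\xi|\ge N/4}\,\hat g(T_N)\|\ge c_0\mu .
\end{equation}
\end{Theorem}

Let $s>1$ and $\lambda^s\ge N^{(s-1)/2}$. Lemma \ref{data} and (\ref{high}) give constants $C_s,c_s>0$ such that
\begin{equation}\label{ratio}
\|S_\lambda g_N\|_{\cH^s}\le C_s\lambda^s,\qquad
\|S_\lambda g(T_N)\|_{\cH^s}\ge c_s\lambda^s\,N^{s-1}\ell^{-2}.
\end{equation}
Taking for $g$ the exact solution shows that (\ref{cr}) amplifies $\cH^s$ norms by arbitrarily large factors. We now transfer this to (\ref{gp}).

\begin{Theorem}\label{thgp}
For every $s>1$ there exists $C(s)$ such that the following holds. For all $0<\delta\le1$ and $M\ge2$, there are a radial solution $u\in C^1(\R;\cS)$ of (\ref{gp}) and a time $0<T\le(M/\delta)^{C(s)}$ with
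$$
\|u(0)\|_{\cH^s}\le\delta,\qquad\|u(T)\|_{\cH^s}\ge M .
$$
\end{Theorem}

\begin{proof}
Let $N$ be the least integer, above a large constant depending on $s$, such that $c_sN^{s-1}\ell^{-2}\ge C_sM/\delta$. It is bounded by a power of $M/\delta$. Put
$$
J=\lceil 2T_N\delta^{-2}N^{12+2s}\rceil,\qquad \eps=(2T_N/J)^{1/2}\le\delta N^{-6-s},\qquad T=\pi J .
$$
The time $t=T$ corresponds to $\tau=T_N$, and $T$ is bounded by a power of $M/\delta$.

Let $\tilde u$ be the solution of (\ref{gp}) with initial value $\eps g_N$, and let $v,g$ be associated with it by (\ref{corr}). Initially $\|v\|_{\cH^2}\le N/4$. As long as $\|v\|_{\cH^2}\le N$ and $t\le T$, lemma \ref{avg} bounds the residual by $N^{-6}$. Theorem \ref{thcr} and lemma \ref{avg} then give $\|v\|_{\cH^2}\le N/2$. By continuity this holds on $[0,T]$. Hence $\tilde u(T)=\eps g(T_N)$, and $g$ satisfies (\ref{high}).

Define $\lambda$ by $C_s\eps\lambda^s=\delta$, so that $\lambda^s\ge N^{(s-1)/2}$. By lemma \ref{dil}, the solution $u$ with initial value $\eps S_\lambda g_N$ satisfies $u(T)=\eps S_\lambda g(T_N)$. We conclude by (\ref{ratio}).
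\end{proof}

We turn to the cigar-shaped trap:
\begin{equation}\label{cigar}
i\partial_t\Psi=\mathcal D\Psi+|\Psi|^2\Psi,\qquad \mathcal D=H-\partial_{x_3}^2,\qquad (x,x_3)\in\R^2\times\R .
\end{equation}
For functions on $\R^3$, let $\|\Phi\|_{\cH^s}=\|\mathcal D^{s/2}\Phi\|$ and
$$
\|\Phi\|_S=\|\Phi\|_{\cH^s}+\|x_3\Phi\|,\qquad
\|\Phi\|_{S^+}=\|\Phi\|_S+\|(1-\partial_{x_3}^2)^4\Phi\|_S+\|x_3\Phi\|_S .
$$
Denote by $\tilde\Phi(\eta)$ the Fourier transform in $x_3$. In our conventions, the theorem of Hani and Thomann \cite{ht} on modified wave operators reads as follows, $\varkappa>0$ being a normalization constant.

\begin{quote}
\emph{For each integer $s\ge8$ there exists $\eps_0>0$ with this property. Suppose that $\|\Phi(0)\|_{S^+}\le\eps_0$ and that $i\partial_\tau\tilde\Phi(\tau,\eta)=\varkappa\,\cT(\tilde\Phi(\tau,\eta))$ for each $\eta$. Then (\ref{cigar}) has a solution $\Psi\in C([0,\infty);\cH^s)$ such that $\|e^{it\mathcal D}\Psi(t)-\Phi(\log t)\|_{\cH^s}\to0$ as $t\to\infty$.}
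\end{quote}

\begin{Theorem}\label{thcigar}
Let $s\ge8$ be an integer. Equation (\ref{cigar}) has solutions $\Psi\in C([0,\infty);\cH^s)$ of arbitrarily small mass such that
$$
\limsup_{t\to\infty}\frac{\|\Psi(t)\|_{\cH^s}}{(\log t)^\theta}=\infty\qquad\text{for all }\theta<\frac{s-1}{s+2}.
$$
\end{Theorem}

\begin{proof}
Let $N_j=2^j$, $\lambda_j^s=N_j^{(s-1)/2}$ and $\eps_j=j^{-s-10}\lambda_j^{-s}$. Take $\phi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac14,\frac14]$, and set
$$
\tilde\Phi(0,\eta)=\sum_{j\ge j_0}\eps_j\,\phi(\eta-j)\,S_{\lambda_j}g_{N_j}.
$$
By (\ref{ratio}), the $j$th term has $S^+$ norm at most $Cj^{s+8}\eps_j\lambda_j^s=Cj^{-2}$. The quoted theorem therefore applies for large $j_0$. The mass of the resulting solution is $\|\Phi(0)\|^2$, which tends to zero as $j_0\to\infty$.

Let $g^j$ solve (\ref{cr}) with $g^j(0)=g_{N_j}$. For $|\eta-j|\le\frac14$ we have $\tilde\Phi(\tau,\eta)=\eps_jS_{\lambda_j}g^j(\varkappa\eps_j^2\tau)$. At the time
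$$
\tau_j=\frac{T_{N_j}}{\varkappa\eps_j^2}\simeq j^{2s+20}\,2^{j(s+2)},
$$
estimate (\ref{ratio}) gives $\|\Phi(\tau_j)\|_{\cH^s}\ge c\,j^{-s-12}\,2^{j(s-1)}$. Since $e^{it\mathcal D}$ is an isometry of $\cH^s$, the result follows by taking $t=e^{\tau_j}$.
\end{proof}

\section{Control of the shell via modulation estimates}\label{proof}

This section contains the proof of theorem \ref{thcr}. The shell pushes back on the Gaussian, so we first pass to a frame that follows the Gaussian. We then remove the quadratic terms, and show that the shell remains concentrated near the mode $n=P$ and slowly varying in $n$. A dot denotes $\partial_\tau$, and $F=i\dot g-\cT(g)$.

\subsection{The moving frame}

We write $g=Uz$, where $U(\tau)\in\mathsf G$ solves
\begin{equation}\label{frame}
i\dot U=UG,\quad U(0)=\mathrm{Id},\qquad G=\gamma+\Omega\nn+bL^*+\bar bL,\quad \Omega=-\frac{\beta_P}{P+1}.
\end{equation}
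With $\tilde F=U^{-1}F$, the invariance of $\cT$ gives
\begin{equation}\label{eqz}
i\dot z=\cT(z)-Gz+\tilde F .
\end{equation}
The parameters $\gamma\in\R$ and $b\in\mathbb C$ are defined by
\begin{equation}\label{par}
\gamma\Re z_0=\Re\big(\cT(z)+\tilde F\big)_0,\qquad b\Re z_0+2\bar bz_2=\big(\cT(z)+\tilde F\big)_1 .
\end{equation}
As long as $\Re z_0>2|z_2|$, this turns (\ref{frame}) into an ordinary differential equation on $\mathsf G$, continuous in $\tau$ and smooth in $U$. By (\ref{eqz}) and (\ref{par}),
$$
\Im\dot z_0=\Re(\bar bz_1),\qquad i\dot z_1=-(\gamma+\Omega-2\Re b)z_1-ib\Im z_0 .
$$
Hence $\Im z_0$ and $z_1$, which vanish initially, vanish identically. We can thus write
$$
z=ah_0+w,\qquad a\in\R,\qquad w=\Pi w,
$$
where $\Pi$ projects on the modes $n\ge2$. Let $A=\operatorname{diag}(\beta_n)$. By (\ref{coef0}) and the symmetries of the coefficients,
\begin{equation}\label{exp}
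\cT(z)=a^3h_0+2a^2Aw+aQ(w)+\cT(w),
\end{equation}
$$
Q(w)_n=\sum_{j+k=n}\beta_j\beta_kw_jw_k+2\sum_k\beta_n\beta_k\bar w_kw_{n+k}.
$$

We work on an interval $[0,\tau_*]\subset[0,T']$ on which
\begin{equation}\label{boot}
\begin{gathered}
\|w\|\le2\mu,\qquad\|(\nn-P)w\|\le2N\mu,\qquad\|Lw\|\le C_*N\mu,\\
a\ge\tfrac12,\qquad\int_0^\tau|b|\le1 .
\end{gathered}
\end{equation}
The constant $C_*$ is fixed in section \ref{prop}, and $N$ is large depending on $C_*$. The symbols $\lesssim$ and $o(1)$ may depend on $C_*$, whereas the constants $C_1,C_2,C_3$ below do not. We shall improve all the bounds in (\ref{boot}).

Write $U=e^{-i\int_0^\tau\gamma}\,V\,e^{-i\Omega\tau\nn}$. Then
$$
i\dot V=V\,e^{-i\Omega\tau\nn}(bL^*+\bar bL)e^{i\Omega\tau\nn},
$$
so that
\begin{equation}\label{V}
\operatorname{dist}_{\mathsf G}(V,\mathrm{Id})\lesssim\int_0^\tau|b| .
\end{equation}
Under (\ref{boot}), $U$ therefore stays in a fixed compact set. The frame can be continued, and $\|\tilde F\|_{\cH^2}\lesssim N^{-6}$.

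\subsection{Multilinear estimates}

Let $m_n=1+n/P$ and $\|f\|_+=\|(m_nf_n)\|$. By (\ref{l2}) and (\ref{der}) with $X=\nn$, the map $\cT$ is bounded for this norm. Also
\begin{equation}\label{plus}
\|(\nn-P)f\|+\|Lf\|\lesssim P\|f\|_+ .
\end{equation}
By (\ref{boot}), $\|w\|_+\lesssim\mu$, and the part $w^{\rm low}$ of $w$ on the modes $n<P/2$ satisfies
\begin{equation}\label{low}
\|w^{\rm low}\|_+\lesssim\mu/N .
\end{equation}

Call a real-bilinear map $B$ \emph{admissible} if
$$
|B(f,f')_n|\lesssim\sum\beta_j\beta_k|f_{n_1}||f'_{n_2}|,
$$
where the sum runs over the triples $(n,n_1,n_2)$ that are permutations of some $(j,k,j+k+\sigma)$ with $|\sigma|\le1$. The map $Q$ is the quadratic form of an admissible map.

\begin{Lemma}\label{bil}
If $B$ is admissible and $w$ satisfies (\ref{boot}), then
$$
\|B(w,f)\|_++\|B(f,w)\|_+\lesssim\ell\mu N^{-1}\|f\|_+ .
$$
\end{Lemma}

\begin{proof}
Let $n_-$ and $n_+$ be the smallest and largest of the three indices. The two largest indices are comparable (after adding $1$), so
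$$
\beta_j\beta_k\lesssim\beta_{n_-}\beta_{n_+},\qquad \frac{m_n}{m_{n_1}m_{n_2}}\lesssim\frac1{m_{n_-}} .
$$
Pair $(m_nB(f,f')_n)$ with a unit vector. For fixed $n_-$, each of the other two indices determines the remaining one up to boundedly many choices. Apply the Cauchy--Schwarz inequality first in these two indices and then in $n_-$. Since $\sum_n\beta_n^2/m_n^2\lesssim\ell$, we get
$$
\|B(f,f')\|_+\lesssim\ell\|f\|_+\|f'\|_+ .
$$
If $f$ or $f'$ is supported in $n\ge P/2$, then $\beta_{n_+}\lesssim N^{-1}$ and the bound gains a factor $N^{-1}$. Use the first bound for $w^{\rm low}$, together with (\ref{low}), and the second for $w-w^{\rm low}$.
\end{proof}

\begin{Lemma}\label{tri}
Let $I=[P/2,3P/2]$ and suppose that $\|y\|+N^{-1}\|(\nn-P)y\|\lesssim\mu$. Then
$$
\|\cT(y,f,y)\|+\|\mathbf 1_I(\nn)\,\cT(y,y,f)\|\lesssim\ell\mu^2N^{-1}\|f\| .
$$
\end{Lemma}

\begin{proof}
Let $y^I=\mathbf 1_I(\nn)y$. Since $\|y-y^I\|\lesssim\mu/N$, estimate (\ref{l2}) allows us to replace $y$ by $y^I$. The Cauchy--Schwarz inequality with the weight $1+|n-P|/N$ gives $\|y^I\|_{\ell^1}\lesssim\mu N^{1/2}$.

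In the coefficients that now occur, either $k,l\in I$ or $j,m\in I$. By transposition it suffices to treat $k,l\in I$. Each column of a matrix in (\ref{coef}) then has an entry at least $P/4$, whence
$$
C_{jm}^{kl}\lesssim P^{-1}\sum(\beta_{i_{11}}+\beta_{i_{21}})(\beta_{i_{12}}+\beta_{i_{22}})\lesssim P^{-1}\sum_{n\le3P/2}\beta_n^2\lesssim\ell/P .
$$
Here we used that any one entry determines the matrix. Young's inequality gives the bound $(\ell/P)\|y^I\|_{\ell^1}^2\|f\|$.
\end{proof}

\begin{Lemma}\label{mod}
Under (\ref{boot}),
$$
|a^2-1|\lesssim\mu^2,\qquad|\dot a|+|\gamma-a^2|+|b|\lesssim\mu^2N^{-1},\qquad|\Im b|\lesssim\mu^2N^{-2}.
$$
In particular $\int_0^\tau|b|\lesssim\ell^{-4}$.
\end{Lemma}

\begin{proof}
The norm $\|g\|$ varies by at most $T_NN^{-6}\lesssim\mu^2$, and $\|g\|^2=a^2+\|w\|^2$. This gives the first bound. Next,
$$
Q(w)_0=2\sum\beta_k|w_k|^2,\qquad Q(w)_1=\sum\beta_k\bar w_kw_{k+1}
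$$
are $O(\mu^2/N)$ by (\ref{low}), and $\|\cT(w)\|\lesssim\mu^3\le\mu^2/N$. The second bound follows from (\ref{par}), (\ref{exp}) and $\dot a=\Im(\cT(w)+\tilde F)_0$.

By (\ref{coef0}) and lemma \ref{bil}, $|\cT(w)_1|\lesssim\ell\mu^3/N$. Also $|w_2|\lesssim\mu/N$. Hence (\ref{par}) gives $|b-Q(w)_1|\lesssim\mu^2N^{-2}$. In $\Im Q(w)_1$, the indices $k<P/2$ contribute $O(\mu^2N^{-2})$ by (\ref{boot}). For the other indices we use
$$
\Im(\bar w_kw_{k+1})=\frac{\Im\big(\bar w_k(Lw)_k\big)}{k+1}.
$$
Their contribution is $O(N^{-3}\|w\|\|Lw\|)=O(\mu^2N^{-2})$.
\end{proof}

\subsection{Removal of the quadratic terms}

Put $\nu=1-2A=\operatorname{diag}(\nu_n)$. For $j,k\ge2$, let
$$
d_{jk}=\nu_j+\nu_k-\nu_{j+k}=1-2\beta_j-2\beta_k+2\beta_{j+k}.
$$
By (\ref{beta}) the sequence $\beta$ is convex, so $d_{jk}$ is nondecreasing in each index. Therefore
$$
d_{jk}\ge d_{22}=3/64>0 .
$$
Let $x_{jk}=\beta_j\beta_k/d_{jk}$ for $j,k\ge2$, and $x_{jk}=0$ otherwise. These coefficients are symmetric, and (\ref{beta}) gives
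\begin{equation}\label{symb}
|x_{jk}|+(j+1)|x_{j+1,k}-x_{jk}|\lesssim\beta_j\beta_k .
\end{equation}
Define $y=w+a^{-1}\cX(w)$, where $\cX=\cX^++\cX^-$ and
$$
\cX^+(w)_n=\sum_{j+k=n}x_{jk}w_jw_k,\qquad\cX^-(w)_n=-2\sum_kx_{nk}\bar w_kw_{n+k}.
$$
Then $y=\Pi y$. Lemma \ref{bil} and (\ref{plus}) give $\|y-w\|_+\lesssim\ell\mu^2/N$ and
\begin{equation}\label{yw}
N\|y-w\|+\|(\nn-P)(y-w)\|+\|L(y-w)\|=o(1)\,N\mu .
\end{equation}

\begin{Lemma}\label{nf}
One has
\begin{equation}\label{eqy}
i\dot y=\Pi\big[(2a^2A-G)y+\cT(y)\big]+R,\qquad\|R\|_+\lesssim\ell^2\mu^3N^{-2}.
\end{equation}
\end{Lemma}

\begin{proof}
By (\ref{eqz}) and (\ref{exp}), $i\dot w=\Lambda w+E$, where
$$
\Lambda=\Pi(2a^2A-G)\Pi,\qquad E=\Pi\big(aQ(w)+\cT(w)+\tilde F\big).
$$
Lemma \ref{bil} gives $\|E\|_+\lesssim\ell\mu^2/N$. For a symmetric operator $Y$, set
$$
\ad_Y=iD\cX(w)[-iYw]-\Pi Y\cX(w).
$$
Then
$$
i\dot y=\Lambda y+E+a^{-1}\ad_\Lambda+\,ia^{-1}D\cX(w)[-iE]-i\dot aa^{-2}\cX(w).
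$$
On the range of $\Pi$, the operator $\Lambda$ is the compression of
$$
-a^2\nu-(\gamma-a^2)-(\Omega-2\Re b)\nn-(bK_++\bar bK_-).
$$
The definition of $\cX$ gives
$$
\ad_\nu=\Pi Q(w),\qquad\ad_{\nn}=0,\qquad\ad_1=\cX^+(w)-\cX^-(w).
$$
The first identity cancels the term $a\Pi Q(w)$ in $E$.

In $\ad_{bK_++\bar bK_-}$, the coefficient of each monomial is a bounded multiple of $b$ or $\bar b$ times one of the expressions
$$
(j+k+1)x_{jk}-(j+1)x_{j+1,k}-(k+1)x_{j,k+1},\qquad (j+k)x_{jk}-jx_{j-1,k}-kx_{j,k-1}.
$$
The three indices involved are $(j,k,j+k+1)$ in the first case and $(j,k,j+k-1)$ in the second. Both expressions are $O(\beta_j\beta_k)$ by (\ref{symb}). This term is therefore $|b|$ times an admissible form in $w$.

By lemmas \ref{bil} and \ref{mod}, the terms containing $b$, $\gamma-a^2$ or $\dot a$ are $O(\ell\mu^4N^{-2})$ in the norm $\|\cdot\|_+$. The term $D\cX(w)[-iE]$ is $O(\ell^2\mu^3N^{-2})$. Finally
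$$
\|\cT(w)-\cT(y)\|_+\lesssim\ell\mu^4/N,\qquad\|\tilde F\|_+\lesssim N^{-6}.
$$
All of these are $O(\ell^2\mu^3N^{-2})$.
\end{proof}

\subsection{Propagation of the bounds}\label{prop}

We use repeatedly that $i\dot f=Yf+r$, with $\langle Yf,f\rangle$ real, implies $|\frac d{d\tau}\|f\||\le\|r\|$. The inner product $\langle\cT(y,y,f),f\rangle$ is real by the definition of $\cT$. We also note that
\begin{equation}\label{budget}
T_N\,\ell^2\mu^3\lesssim\ell^{-2}N\mu .
\end{equation}

\medskip\noindent\emph{Mass of the shell.}
Equation (\ref{eqy}) gives $|\frac d{d\tau}\|y\||\le\|R\|$. With (\ref{yw}) and (\ref{budget}),
\begin{equation}\label{i1}
\|w\|=(1+o(1))\mu .
\end{equation}

\medskip\noindent\emph{Concentration near $n=P$.}
Let $p=(\nn-P)y$. By (\ref{der}) and (\ref{eqy}),
$$
i\dot p=\Pi\big[(2a^2A-G)p+2\cT(y,y,p)\big]-\Pi\big([\nn,G]y+\cT(y,p,y)\big)+(\nn-P)R .
$$
The first bracket does not affect $\|p\|$. Since
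$$
[\nn,G]=bL^*-\bar bL+2i(\Im b)\,\nn,
$$
lemma \ref{mod} gives $\|[\nn,G]y\|\lesssim\mu^3$. This is where the sharper bound on $\Im b$ is needed. Lemma \ref{tri} gives $\|\cT(y,p,y)\|\lesssim\ell\mu^3$, and (\ref{plus}) gives $\|(\nn-P)R\|\lesssim\ell^2\mu^3$. By (\ref{budget}), (\ref{yw}) and lemma \ref{data},
\begin{equation}\label{i2}
\|p\|\le(1+o(1))N\mu,\qquad\|(\nn-P)w\|\le(1+o(1))N\mu .
\end{equation}

\medskip\noindent\emph{Slow variation in $n$.}
Let $\chi=\chi_0(\nn/P)$, where $0\le\chi_0\le1$ is smooth, supported in $[\frac12,\frac32]$ and equal to $1$ on $[\frac34,\frac54]$. Put $q=\chi Ly$. Since $\chi L\Pi=\chi L$,
\begin{align*}
i\dot q={}&(2a^2A-G)q+\chi[L,2a^2A-\Omega\nn]y\\
&-b\chi[L,L^*]y-[\chi,bL^*+\bar bL]Ly+\chi L\cT(y)+\chi LR .
\end{align*}
The second line is $O(\ell^2\mu^3)$. For its first two terms this follows from (\ref{ops}), the uniform boundedness of $[\chi,K_\pm]$, and lemma \ref{mod}. For the third, use
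$$
L\cT(y)=2\cT(y,y,Ly)-\cT(y,L^*y,y)
$$
and lemma \ref{tri}. For the last, use (\ref{plus}).

By (\ref{beta}),
$$
\big([L,2a^2A-\Omega\nn]y\big)_n=-\big(a^2\beta_n+(n+1)\Omega\big)y_{n+1}.
$$
The frequency $\Omega$ was chosen so that $\beta_n+(n+1)\Omega$ vanishes at $n=P$. For $n\in I$ this quantity is bounded by $C_1N^{-3}|n-P|$. Using also $|a^2-1|\lesssim\mu^2$, we obtain
$$
\frac d{d\tau}\|q\|\le C_1N^{-3}(\|p\|+\|y\|)+O(\ell^2\mu^3).
$$
Hence $\|q\|\le C_2N\mu$ for large $N$, by (\ref{i2}), (\ref{budget}) and lemma \ref{data}. Where $\chi\ne1$, the entry $|(Ly)_n|$ is bounded by an absolute constant times $|p_n|+|p_{n+1}|$. With (\ref{yw}) this yields
\begin{equation}\label{i3}
\|Lw\|\le C_3N\mu .
\end{equation}

Choose $C_*>C_3$, and also larger than the constant in the bound on $Lw^0$. Then (\ref{boot}) holds strictly at $\tau=0$, and it is strictly improved by (\ref{i1}), (\ref{i2}), (\ref{i3}) and lemma \ref{mod}. By continuity, the frame exists and these estimates hold on all of $[0,T']$.

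\subsection{End of the proof of theorem \ref{thcr}}

Since $U$ stays in a compact set,
$$
\|g\|_{\cH^2}\lesssim1+P\mu=1+N\ell^{-2}.
$$
This gives the first assertion.

Suppose now that $T'=T_N$, and evaluate everything at that time. We have $|\Omega|T_N=\pi$, so $e^{-i\Omega T_N\nn}=(-1)^{\nn}$. By (\ref{ops}), this operator conjugates $-\Delta$ to $H+\Delta$. By (\ref{V}) and lemma \ref{mod}, $V$ is at distance $o(1)$ from the identity. Thus $V^*(-\Delta)V+\Delta$ is a combination of $1,\nn,K_\pm$ with coefficients $o(1)$. For $f=Uw$, it follows from (\ref{ops}) and (\ref{i1})--(\ref{i3}) that
$$
\|\nabla f\|^2=\langle(4\nn+1+L+L^*)w,w\rangle+o(P\mu^2)=(4+o(1))N^2\mu^2 .
$$
On the other hand $\|f\|\le2\mu$ and $\|\Delta f\|\lesssim N^2\mu$. Splitting the frequencies at $N/4$ gives
$$
N^2\mu^2\le\|\nabla f\|^2\le\tfrac14N^2\mu^2+\|\Delta f\|\,\|\mathbf 1_{|\xi|\ge N/4}\hat f\| .
$$
Hence $\|\mathbf 1_{|\xi|\ge N/4}\hat f\|\gtrsim\mu$. The other part $aUh_0$ of $g$ is bounded in $\cH^2$, so its frequencies above $N/4$ have norm $O(N^{-2})=o(\mu)$. This proves (\ref{high}). \qed

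\section{Conclusion}\label{conclusion}

We have proved that the planar Gross--Pitaevskii equation with a harmonic trap has arbitrarily small solutions whose $\cH^s$ norm becomes arbitrarily large in polynomial time. This holds for every $s>1$, that is, for every index above the one controlled by the energy. With one direction left untrapped, infinitely many such transfers can take place on disjoint longitudinal frequencies, and this gives unbounded solutions.

We have not constructed a single solution of (\ref{gp}) that is unbounded in $\cH^s$, which is the strong form of Bourgain's question for this equation. Each of our solutions is followed through one transfer only. Chaining infinitely many of them in the plane would require control of the earlier shells for all times. The powers of $M/\delta$ and of $\log t$ are not claimed to be optimal. Finally, the dilation symmetry is specific to the mass-critical power and to isotropic traps, and the proof does not extend as it stands to anisotropic traps or to the fully trapped cubic equation in three dimensions.

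\appendix
\section*{Appendix. Coefficients of the amplitude equation}

We prove (\ref{coef}). Related generating functions are studied in \cite{bbe}. By the definition of $\cT$,
$$
C_{jm}^{kl}=2\pi\int_{\R^2}h_jh_mh_kh_l\qquad\text{for }j+m=k+l,
$$
and the signs $(-1)^n$ cancel in this product. For small $r$,
$$
\sum_n(-r)^nh_n=\pi^{-1/2}(1-r)^{-1}\exp\Big(-\frac{1+r}{1-r}\,\frac{|x|^2}2\Big).
$$
Multiply four such series, with parameters $r_1,\dots,r_4$, and integrate. If $e_1,\dots,e_4$ are the elementary symmetric functions of these parameters, $2\pi$ times the integral equals
$$
\big(1-e_4-\tfrac12(e_1-e_3)\big)^{-1}.
$$
The terms with $j+m=k+l$ are selected by taking
$$
(r_1,r_2,r_3,r_4)=(t_1e^{-i\theta},t_2e^{-i\theta},s_1e^{i\theta},s_2e^{i\theta})
$$
and averaging over $\theta$. The mean of $(\alpha-\frac12\alpha'e^{-i\theta}-\frac12\alpha''e^{i\theta})^{-1}$ is $(\alpha^2-\alpha'\alpha'')^{-1/2}$. Here
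$$
\alpha=1-t_1t_2s_1s_2,\quad\alpha'=t_1+t_2-t_1t_2(s_1+s_2),\quad\alpha''=s_1+s_2-s_1s_2(t_1+t_2),
$$
and expanding gives $\alpha^2-\alpha'\alpha''=\prod_{a,b=1}^2(1-t_as_b)$. Consequently
$$
\sum_{j+m=k+l}C_{jm}^{kl}\,t_1^jt_2^ms_1^ks_2^l=\prod_{a,b=1}^2(1-t_as_b)^{-1/2}.
$$
Formula (\ref{coef}) follows from $(1-r)^{-1/2}=\sum\beta_nr^n$.

\end{document}
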